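\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\def\AA{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\GG{\mathbf{G}}
\def\HH{\mathbf{H}}
\def\Aa{\mathscr{A}}
\def\Ff{\mathscr{F}}
\def\Oo{\mathscr{O}}
\def\qlb{\overline{\mathbb{Q}}_\ell}
\def\zlb{\overline{\mathbb{Z}}_\ell}
\def\flb{\overline{\mathbb{F}}_\ell}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\GSp{\mathrm{GSp}}
\def\GSpin{\mathrm{GSpin}}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Res{\mathrm{Res}}
\def\Std{\mathrm{Std}}
\def\spin{\mathrm{spin}}
\def\Sh{\mathrm{Sh}}
\def\FS{\mathrm{FS}}
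\def\W{\mathrm{W}}
\def\BC{\boldsymbol{\mathsf{t}}}
\def\rl{\boldsymbol{\mathsf{r}}_\ell}

\title[Local transfer, congruences and Fargues--Scholze parameters]
{Congruences mod $\ell$ for the local transfer, and Fargues--Scholze
parameters of symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a quasi-split symplectic, special orthogonal or unitary group over
a $p$-adic field, with $p$ arbitrary, and let $\ell\neq p$ be a prime. We
prove that, if the reductions mod $\ell$ of two integral irreducible
$\ell$-adic representations of $G$ have one component in common, then their
transfers to the general linear group have the same mod $\ell$ supercuspidal
support. If the representations are tempered, the reductions of the transfers
share a generic component. M\'inguez and S\'echerre proved this for odd $p$ and
cuspidal representations, assuming that one reduction contains the other. We
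also prove that the Fargues--Scholze correspondence for $\Sp_{2n}$ is the
semi-simplification of Arthur's, for every $n$ and every $p$-adic field. This
was the last family of quasi-split classical groups for which the comparison
was open. It identifies the supercuspidal support above in terms of the common
component.
\end{abstract}

\maketitle

\noindent 2010 Mathematics Subject Classification: 22E50, 11F70, 11S37

\noindent Keywords and Phrases: Bernstein centre, Classical group, Congruences
mod $\ell$, Fargues--Scholze parameter, Functorial transfer, Monodromy

\section{Introduction}

\subsection{}

Let $p$ be any prime number, $F$ a finite extension of $\QQ_p$ and $G$ the
group of $F$-points of a quasi-split symplectic, special orthogonal or unitary
group. We put $E=F$ in the first two cases. In the third one, $E$ is the
quadratic extension of $F$ entering the definition of $G$. The endoscopic
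classification (\cite{Arthur,Mok}) attaches a Langlands parameter to each
irreducible smooth complex representation $\pi$ of $G$. Through the standard
representation $\Std$ of the dual group, of dimension $N$ say, this parameter
determines an irreducible representation $\BC(\pi)$ of $\GL_N(E)$, the
\emph{transfer} of $\pi$. We write $\lambda(\pi)$ for the semi-simple
$N$-dimensional representation of the Weil group $\W_E$ which corresponds to
the cuspidal support of $\BC(\pi)$.

\subsection{}

Given a prime $\ell\neq p$, we identify $\CC$ with $\qlb$ by means of a field
isomorphism $\iota$, so that $\BC$ becomes a map $\BC_\ell$ on
$\qlb$-representations. An irreducible $\qlb$-representation $\pi$ is
\emph{integral} if it has a stable $\zlb$-lattice $L$. The
semi-simplification of $L\otimes\flb$ is then denoted $\rl(\pi)$.

M\'inguez and S\'echerre (\cite{MS} Theorem 1.1) compared
$\rl(\BC_\ell(\pi_1))$ with $\rl(\BC_\ell(\pi_2))$ under three assumptions: $p$
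is odd, $\pi_1$ and $\pi_2$ are cuspidal, and $\rl(\pi_1)$ is contained in
$\rl(\pi_2)$. They raised the question whether one common component is enough
(\cite{MS} 1.6). Our main theorem answers it, and removes the other two
assumptions.

\begin{theo}\label{MAIN}
Let $\pi_1,\pi_2$ be integral irreducible $\qlb$-representations of $G$ such
that $\rl(\pi_1)$ and $\rl(\pi_2)$ have an irreducible component in common.
\begin{enumerate}
\item Both $\BC_\ell(\pi_1)$ and $\BC_\ell(\pi_2)$ are integral.
\item All components of $\rl(\BC_\ell(\pi_1))$ and of $\rl(\BC_\ell(\pi_2))$
have one and the same supercuspidal support.
\item These two reductions share a generic component if and only if
$\BC_\ell(\pi_1)$ and $\BC_\ell(\pi_2)$ are generic, and this component is then
unique. This is the case when $\pi_1,\pi_2$ are tempered, in particular when
they are cuspidal and $G$ is not the split group $\SO_2(F)$.
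\end{enumerate}
\end{theo}

It is a consequence of an integrality property of the Bernstein centre. For a
matrix $A$ of size $N$, let $c_j(A)$ be the coefficient of $T^{N-j}$ in
$\det(T-A)$. For $x\in\W_E$ and $1\leqslant j\leqslant N$, there is an element
$z_{x,j}$ of the complex Bernstein centre of $G$ acting on each irreducible
$\pi$ by the scalar $c_j(\lambda(\pi)(x))$ (see Paragraph \ref{centre}). Let
$\overline{\ZZ}\subseteq\CC$ be the ring of algebraic integers.

\begin{theo}\label{CENTRE}
The elements $z_{x,j}$ are defined over $\overline{\ZZ}[1/p]$, that is, they
preserve the submodule $C_c^\infty(G,\overline{\ZZ}[1/p])$ of the regular
representation $C_c^\infty(G,\CC)$.
\end{theo}

\subsection{}

By Theorem \ref{MAIN}, any component $\overline\pi$ of $\rl(\pi)$ determines the
mod $\ell$ supercuspidal support of $\BC_\ell(\pi)$. One would like to
describe this support in terms of $\overline\pi$ alone. There is a natural
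candidate, since Fargues and Scholze \cite{FS} attach a semi-simple parameter
$\varphi^\FS_\pi$ to every irreducible representation $\pi$ over $\qlb$ or
$\flb$. Let $\lambda^\FS(\pi)$ be the semi-simple $N$-dimensional
representation of $\W_E$ obtained from it through $\Std$. What is needed is the
equality
\begin{equation}\label{comp}
\lambda^\FS(\pi)\simeq\lambda(\pi)
\end{equation}
for $\qlb$-representations. For unitary and special orthogonal groups, it is a
theorem of Daniels, van Hoften, Kim and Zhang (\cite{DHKZ2} 1.3), who also treat
$\GSp_4$. Their work extends \cite{Hamann,BHN,Peng}; see also Shen and Wu
\cite{SW}. As is explained in \cite{Peng} and \cite{DHKZ2}, the method stops
at symplectic groups of rank $n\geqslant3$. Indeed, the relevant Shimura
varieties realize the spin representation, from which a parameter cannot be
recovered. We settle this case.

\begin{theo}\label{SP}
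Let $F$ be any $p$-adic field, let $n\geqslant1$ and let $\pi$ be an irreducible
$\qlb$-representation of $\Sp_{2n}(F)$. Then \eqref{comp} holds. Equivalently,
$\varphi_\pi^\FS$ is $\SO_{2n+1}$-conjugate to the semi-simplification of the
parameter attached to $\pi$ by Arthur.
\end{theo}

\begin{coro}\label{MODL}
Let $\pi$ be an integral irreducible $\qlb$-representation of any of our groups
$G$, and $\overline\pi$ a component of $\rl(\pi)$. The supercuspidal support of
every component of $\rl(\BC_\ell(\pi))$ is the one attached to
$\lambda^\FS(\overline\pi)$ by the mod $\ell$ correspondence of Vign\'eras
\cite{Vigl}.
\end{coro}

Here is what was already available towards Theorems \ref{MAIN} and
\ref{CENTRE}, besides \cite{MS}. Dat, Helm, Kurinczuk and Moss \cite{DHKM2}
proved that $\pi$ is integral if and only if its parameter is, which gives
Theorem \ref{MAIN}(1). They conjectured that the semi-simple correspondence
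interpolates over the integral Bernstein centre, and proved it after inverting
the non-banal primes. Whenever \eqref{comp} is known, the two theorems can also
be deduced from \cite{FS}. They are thus new for symplectic groups of rank at
least $3$. Our proof of them is the same for all $G$, and uses neither
\cite{FS} nor \eqref{comp}.

\subsection{}

Let us describe the proof of Theorem \ref{CENTRE}, which occupies Sections
\ref{local} and \ref{definite}. As in \cite{MS}, which follows Khare and
Vign\'eras, we realize $G$ as a local component of a group compact at infinity.
However, we do not globalize the representations $\pi_1$ and $\pi_2$. We show
instead that $z_{x,j}$ acts on algebraic automorphic forms as an $\ell$-adic
limit of integral unramified Hecke operators. It therefore preserves integral
forms. Applying this to Poincar\'e series with small support, of the kind used
in \cite{Henniart}, we find that it preserves integral functions on $G$. No
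type theory is involved, which is why $p=2$ and non-cuspidal representations
cause no trouble.

\subsection{}

Theorem \ref{SP} is proved in Sections \ref{hecke} to \ref{symplectic}. We
retain only one integer from the cohomology of a Shimura variety, the order of
nilpotency of the monodromy operator. On the one hand, it is computed from
Arthur's parameter, thanks to Kret and Shin \cite{KS}. On the other hand, we
bound it in terms of the Fargues--Scholze parameter: it can be large only if
the Frobenius eigenvalues of $\lambda^\FS$, in the \emph{standard}
representation, contain long geometric progressions. To get this bound we carry
an identity from the stack of parameters to the cohomology, as is done for
Eichler--Shimura relations in \cite{Koshikawa,DHKZ1}.

For a given representation, the resulting inequality (Theorem \ref{INEQ}) may
be empty. We therefore apply it on symplectic groups of growing rank, to the
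discrete series obtained by lengthening all Jordan blocks by $2t$, an operation
borrowed from M{\oe}glin's work. If one eigenvalue of $\lambda(\pi)$ were
missing from $\lambda^\FS(\pi)$, a progression of length about $2t$ would be cut
in two, and the inequality would fail for large $t$.

Theorem \ref{MAIN} and Corollary \ref{MODL} are deduced in Section \ref{final}.

\subsection{}

We end with a word on the assumptions. Without genericity, the two reductions
in Theorem \ref{MAIN}(3) may have no common component at all (\cite{MS} 9.3).
Like the definition of $\BC$, all our results rest on the endoscopic
classification, for the completion of which we refer to \cite{AGIKMS,HD}.
Theorem \ref{SP} and Corollary \ref{MODL} use in addition the recent preprints
\cite{DHKZ2,Hansen}. What the proof of Theorem \ref{SP} needs from them is
stated in Theorems \ref{constant} and \ref{igusa}.

\section*{Notation}

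For a $p$-adic field $F$, we write $I_F\supseteq P_F$ for the inertia and wild
inertia subgroups of $\W_F$, and $|\cdot|$ for the unramified character of
$\W_F$ whose value at an arithmetic Frobenius is the cardinality of the residue
field. We fix a continuous surjection $\theta:I_F\to\ZZ_\ell$. The irreducible
$a$-dimensional representation of $\SL_2$ is denoted $S_a$. Parabolic induction
is normalized, and square roots of positive integers in $\qlb$ are the images
by $\iota$ of the positive ones. Given a number field $k$, its ring of ad\`eles
is $\AA=\AA_\infty\times\AA_f$.

\section{Local transfer and the Bernstein centre}\label{local}

In this section, we define the elements $z_{x,j}$ and compute them on
unramified representations.

\subsection{}\label{centre}

If $\tau$ is an irreducible representation of $\GL_m(E)$ with parameter
$\phi:\W_E\times\SL_2(\CC)\to\GL_m(\CC)$, let $\lambda(\tau)$ be the
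representation
\[
x\mapsto\phi\big(x,\mathrm{diag}(|x|^{1/2},|x|^{-1/2})\big)
\]
of $\W_E$. Thus $\lambda(\pi)=\lambda(\BC(\pi))$. Let $c$ be the generator of
$\Gal(E/F)$. The following compatibility with parabolic induction is known: see
\cite{Moeglin}, \cite{Moussaoui} and \cite{DHKM2} Section 7.

\begin{prop}\label{induction}
Let $\tau_1\otimes\dots\otimes\tau_r\otimes\pi_0$ be an irreducible
representation of a Levi subgroup
$\GL_{m_1}(E)\times\dots\times\GL_{m_r}(E)\times G_0$ of $G$. For any
irreducible subquotient $\pi$ of $\tau_1\times\dots\times\tau_r\rtimes\pi_0$,
one has
\begin{equation}\label{eqind}
\lambda(\pi)\simeq\lambda(\pi_0)\oplus\bigoplus_{i=1}^r
\big(\lambda(\tau_i)\oplus\lambda(\tau_i)^{c\vee}\big).
\end{equation}
\end{prop}

Consequently $c_j(\lambda(\pi)(x))$ depends only on the cuspidal support of
$\pi$, and is a regular function on each component of the variety of cuspidal
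supports. By \cite{Bernstein}, it defines an element $z_{x,j}$ of the Bernstein
centre. This element acts on all smooth complex representations of $G$, and
commutes with all $G$-morphisms.

\subsection{}

In the next lemma, we also allow $G=\GL_N(F)$, with $E=F$.

\begin{lemm}\label{satake}
Suppose that $G$ is unramified and $K$ is a hyperspecial subgroup. For any $x$
and $j$, there is an element of $\zlb[K\backslash G/K]$ acting on $\pi^K$ by
$c_j(\lambda(\pi)(x))$, for all irreducible $\pi$.
\end{lemm}

\begin{proof}
A minimal Levi subgroup has the form $T=(E^\times)^m\times T_0$ with $T_0$
compact. If $\pi^K\neq0$, then $\pi$ is a subquotient of the representation
induced from an unramified character
$\omega_1\otimes\dots\otimes\omega_m\otimes1$. By \eqref{eqind}, $\lambda(\pi)$
is the sum of the $\omega_i^{\pm1}$ and of a representation with finite image
which does not depend on $\pi$. (For $\GL_N$, it is the sum of the $\omega_i$.)
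Hence $c_j(\lambda(\pi)(x))$ is given by an element of $\zlb[T/(T\cap K)]$,
necessarily invariant under the Weyl group. It remains to use that the Satake
isomorphism is defined over $\zlb$ (see \cite{MS} 6.1).
\end{proof}

\section{Integral automorphic forms of definite groups}\label{definite}

The goal of this section is Theorem \ref{CENTRE}.

\subsection{}

A complex number whose image under every isomorphism $\iota:\CC\to\qlb$ lies
in $\zlb$, for every $\ell\neq p$, belongs to $\overline{\ZZ}[1/p]$. It thus
suffices to fix $\ell$ and $\iota$, and to prove that $z_{x,j}$ preserves
$C_c^\infty(G,\zlb)$, on which $G$ acts by right translations.

Suppose first that $G$ is a special orthogonal group in two variables, and let
$\chi$ be a character of $G$. Either $G=F^\times$ and
$\lambda(\chi)=\chi\oplus\chi^{-1}$, or $G$ is the norm one group of a quadratic
extension and $\lambda(\chi)$ is induced from the character
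$y\mapsto\chi(y/\overline y)$. In both cases $z_{x,j}$ is a $\ZZ$-linear
combination of translations, and we are done. We exclude this group in the rest
of the section.

\subsection{}

By \cite{MS} Theorem 2.1, where $p=2$ is allowed, there are a totally real
field $k$, a place $w$ with $k_w=F$ and an inner form $\GG$ of a quasi-split
classical $k$-group, compact at the real places and quasi-split at the finite
ones, such that $\GG(k_w)=G$. It is a pure inner form in the orthogonal and
unitary cases and a rigid one in the symplectic case (\cite{MS} 5.6). Let $l$
be the CM extension of $k$ defining $\GG$ in the unitary case, and $l=k$
otherwise, so that $l_w=E$.

Given an automorphic representation $\Pi$ of $\GG(\AA)$ and a finite place $v$
of $l$, we write $\Pi_v$ for the component of $\Pi$ at the place of $k$ below
$v$. If $l\neq k$ and this place splits, we regard $\Pi_v$ as a representation
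of $\GL_N(l_v)$.

Let $\xi$ be an irreducible algebraic representation of $\Res_{k/\QQ}\GG$ over
$\CC$. At each real place, its infinitesimal character has $N$ eigenvalues in
the standard representation. They lie in $\varepsilon+\ZZ$, where
$\varepsilon\in\{0,1/2\}$ depends only on $\GG$. We choose $\xi$ so that, at
each real place, any two of them differ by at least $2$.

\begin{prop}\label{galois}
Let $\Pi$ be an irreducible automorphic representation of $\GG(\AA)$ with
$\Pi_\infty\simeq\xi^\vee$. There is a continuous representation
$\Sigma_\Pi:\Gal(\overline\QQ/l)\to\GL_N(\qlb)$ such that
\[
c_j(\Sigma_\Pi(x))=|x|^{j\varepsilon}\,c_j(\lambda(\Pi_v)(x))
\]
for all finite places $v\nmid\ell$ of $l$, all $x\in\W_{l_v}$ and all $j$.
\end{prop}

\begin{proof}
We use \cite{Taibi} Theorem 4.0.1 in the symplectic and orthogonal cases. In the
unitary case, we use \cite{KMSW} 3.3 and Theorem 1.7.1, the latter for generic
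parameters of pure inner twists only. The representation $\Pi$ has an Arthur
parameter $\psi=\Pi_1[d_1]\oplus\dots\oplus\Pi_r[d_r]$, compatible with its
infinitesimal character, where $\Pi_i$ is a $c$-self-dual cuspidal
representation of $\GL_{N_i}$ over $l$. If some $d_i$ were greater than $1$,
two eigenvalues would differ by $1$. So $\psi$ is generic, and each $\Pi_v$
belongs to the local packet of $\psi_v$.

The infinitesimal character of $\Pi_i$ has distinct eigenvalues in
$\varepsilon+\ZZ$. Hence $\Pi_i|\det|^{\varepsilon+(N_i-1)/2}$ is regular
algebraic and polarizable. By \cite{BLGGT} Theorem 2.1.1, which includes
\cite{Caraiani}, there is a continuous representation $\Sigma_i$ of
$\Gal(\overline\QQ/l)$ whose Frobenius-semi-simple Weil--Deligne representation
at any $v\nmid\ell$ is that of $\Pi_{i,v}|\det|^\varepsilon$ and is pure, so
that $\Pi_{i,v}$ is tempered. The packet of $\psi_v$ is therefore a tempered
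$L$-packet, and $\lambda(\Pi_v)$ is the sum of the $\lambda(\Pi_{i,v})$. We take
$\Sigma_\Pi=\Sigma_1\oplus\dots\oplus\Sigma_r$.
\end{proof}

\subsection{}

Let $M$ be the space of $\xi$, seen over $\qlb$. Let $M^\circ$ be the
$\zlb$-span of a basis, and $m_1$ a vector of this basis. The group
$\GG(k\otimes\QQ_\ell)$ acts continuously on $M$. Let $\Aa$ be the space of
functions $\varphi:\GG(\AA_f)\to M$, right invariant under some open subgroup,
such that
\[
\varphi(\gamma g)=\xi(\gamma)\varphi(g),\qquad
\gamma\in\GG(k),\quad g\in\GG(\AA_f).
\]
It is a direct sum of representations $\Pi_f$, with $\Pi$ as in Proposition
\ref{galois} (\cite{Gross} Section 8). We say that $\varphi$ is \emph{integral}
if $\xi(g_\ell)^{-1}\varphi(g)\in M^\circ$ for all $g$, where $g_\ell$ is the
component of $g$ above $\ell$. Right translation at a place not dividing $\ell$
preserves integrality. Since $\Aa$ is a smooth representation of $G=\GG(k_w)$,
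the element $z_{x,j}$ acts on it.

\begin{lemm}\label{preserve}
If $\varphi\in\Aa$ is integral, so is $z_{x,j}\varphi$.
\end{lemm}

\begin{proof}
Write $\varphi$ as a finite sum of isotypic components $\varphi_\Pi$. Fix
$g\in\GG(\AA_f)$, and consider the continuous class function
\[
\beta:\Gal(\overline\QQ/l)\to M,\qquad
\beta(\sigma)=\sum_\Pi c_j(\Sigma_\Pi(\sigma))\,
\xi(g_\ell)^{-1}\varphi_\Pi(g).
\]
For almost all $v\nmid\ell$, the form $\varphi$ is fixed by a hyperspecial
subgroup at the place below $v$. Let $\sigma$ be a Frobenius element at such a
$v$. By Proposition \ref{galois} and Lemma \ref{satake}, the form
$\sum c_j(\Sigma_\Pi(\sigma))\varphi_\Pi$ is the image of $\varphi$ by a Hecke
operator at this place with coefficients in $\zlb$. It is thus integral, and
$\beta(\sigma)\in M^\circ$. As $M^\circ$ is closed in $M$, Chebotarev's theorem
shows that $\beta$ takes all its values in $M^\circ$. For
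$x\in\W_E=\W_{l_w}$, Proposition \ref{galois} gives
\[
\beta(x)=|x|^{j\varepsilon}\,\xi(g_\ell)^{-1}(z_{x,j}\varphi)(g),
\]
and $|x|^{j\varepsilon}$ is a unit of $\zlb$.
\end{proof}

\subsection{}

We now prove Theorem \ref{CENTRE}. Write $z=z_{x,j}$. Let $U$ be a compact open
subgroup of $\GG(\AA_f^w)$ whose projection to $\GG(k\otimes\QQ_\ell)$
stabilizes $M^\circ$. For $f\in C_c^\infty(G,\qlb)$, set
\[
P_Uf(g)=\sum_{\gamma\in\GG(k)}f(\gamma g_w)\,\mathbf 1_U(\gamma g^w)\,
\xi(\gamma)^{-1}m_1,\qquad g=(g_w,g^w)\in\GG(\AA_f).
\]
As $\GG(\AA_\infty)$ is compact, $\GG(k)$ is discrete in $\GG(\AA_f)$ and the
sum is finite. This defines a $G$-morphism $P_U:C_c^\infty(G,\qlb)\to\Aa$, hence
$P_U(zf)=zP_Uf$.

Assume that $f$ has values in $\zlb$. Whenever $\gamma g^w\in U$, the vector
$\xi(\gamma g_\ell)^{-1}m_1$ lies in $M^\circ$. So $P_Uf$ is integral, and by
Lemma \ref{preserve} so is $P_U(zf)$. Evaluating at $g\in G$, we get
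\[
\sum_{\gamma\in\GG(k)\cap U}(zf)(\gamma g)\,\xi(\gamma)^{-1}m_1\in M^\circ .
\]
The function $zf$ has compact support and does not depend on $U$. Only finitely
many $\gamma$ contribute to the sum, and by shrinking $U$ we remove all those
different from $1$. Thus $(zf)(g)\,m_1\in M^\circ$, that is,
$(zf)(g)\in\zlb$. \qed

\section{Monodromy and Hecke operators}\label{hecke}

In Sections \ref{hecke} to \ref{symplectic}, we have $N=2n+1$ and
representations have coefficients in $\qlb$. We fix an element $\Phi\in\W_F$
such that $Q=|\Phi|>1$. The dual group of $\GSp_{2n}$ is $\GSpin_N$. It has the
representation $\Std$, with image $\SO_N$, and the faithful representation
$\spin$, of dimension $2^n$. In this section, we bound the monodromy on the
Hecke operator attached to $\spin$.

\subsection{}

A \emph{segment} of length $b\geqslant1$ is a set $\{y,yQ,\dots,yQ^{b-1}\}$ with
$y\in\qlb^\times$. For a partition $\mathbf b=(b_1,b_2,\dots)$, put
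\[
h(\mathbf b)=\frac14\sum_i\left\lfloor\frac{b_i^2}{2}\right\rfloor .
\]
For a finite multiset $X$ of elements of $\qlb^\times$, let $h(X)$ be the
maximum of $h(\mathbf b)$ over all ways of writing $X$ as a sum of segments,
$\mathbf b$ being the list of their lengths. The multiset of eigenvalues of a
matrix $A$ is denoted $\mathrm{sp}(A)$.

\begin{lemm}\label{sl2}
Let $e$ be a nilpotent element of the Lie algebra of $\GSpin_N$, and let
$\mathbf b$ be the Jordan type of $\Std(e)$.
\begin{enumerate}
\item The largest integer $m\geqslant0$ such that $\spin(e)^m\neq0$ is
$h(\mathbf b)$.
\item If $g\in\GSpin_N(\qlb)$ satisfies $\mathrm{Ad}(g)e=Qe$, then
$h(\mathbf b)\leqslant h(\mathrm{sp}(\Std(g)))$.
\end{enumerate}
\end{lemm}

\begin{proof}
Complete $e$ to an $\mathfrak{sl}_2$-triple. The integer in (1) is the highest
weight of $\mathfrak{sl}_2$ in $\spin$. If the weights in $\Std$ are
$0,\pm w_1,\dots,\pm w_n$, those in $\spin$ are the
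$(\pm w_1\pm\dots\pm w_n)/2$. The highest one is thus a quarter of the sum of
the absolute values of the weights in $\Std$. For $S_b$, this sum is
$\lfloor b^2/2\rfloor$, whence (1).

Write the space of $\Std$ as $\bigoplus_b M_b\otimes S_b$, and let $d$ be the
automorphism acting by $Q^{i/2}$ in weight $i$. Then $\Std(g)d^{-1}$ commutes
with $\Std(e)$. So it preserves the weight filtration, and acts on the
associated graded space through an element of $\prod_b\GL(M_b)$. Each
eigenvalue on $M_b$ contributes a segment of length $b$ to
$\mathrm{sp}(\Std(g))$, whence (2).
\end{proof}

\subsection{}\label{FSfacts}

We collect what we need from \cite{FS}. By \cite{FS} Theorem I.9.6, the map
$\pi\mapsto\varphi_\pi^\FS$ is compatible with products, Weil restrictions,
parabolic induction and morphisms inducing an isomorphism of adjoint groups.
For $\GL_m$, it is the map $\lambda$. In particular, \eqref{eqind} holds for
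symplectic groups with $\lambda^\FS$ in place of $\lambda$.

Let $\HH$ be the product of $\Res_{F/\QQ_p}\GSp_{2n}$ with any connected
reductive $\QQ_p$-group, and put $H=\HH(\QQ_p)$. The factor of $\widehat\HH$
indexed by the inclusion $F\subseteq\overline\QQ_p$ is fixed by $\W_F$, which
gives a projection
\[
\mathrm{pr}:\widehat\HH\rtimes\W_F\to\GSpin_N .
\]
Let $V$ be either $\spin\circ\mathrm{pr}$ or its dual. For a parameter $\varphi$
of $\HH$, put $\varphi_F=\mathrm{pr}\circ\varphi|_{\W_F}$. If $\tau$ is an
irreducible representation of $H$ and $\delta$ is an irreducible constituent of
its restriction to $\Sp_{2n}(F)$, the above compatibilities give
\begin{equation}\label{restr}
\Std\circ(\varphi^\FS_\tau)_F\simeq\lambda^\FS(\delta).
\end{equation}

Let $\Oo$ be the ring of integers of $L=\QQ_\ell(\sqrt p)$. For an
$\Oo$-algebra $\Lambda$, write
$D(\Lambda)=D_{\rm lis}(\mathrm{Bun}_\HH,\Lambda)$. Let $i$ be the open
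immersion of the stratum of the trivial bundle. The functor $i^*$ takes values
in complexes of smooth representations of $H$, and has a fully faithful left
adjoint $i_!$. We use the following facts.
\begin{itemize}
\item[(a)] The Hecke operator $T_V$ is an endofunctor of $D(\Lambda)$ with an
action of $\W_F$, compatible with change of coefficients. It preserves compact
objects, and $T_{V^\vee}$ is adjoint to it (\cite{FS} IX.2).
\item[(b)] Let $A\in D(L)$ be compact. For a small enough open subgroup $P$ of
$P_F$, normal in $\W_{\QQ_p}$, let $Z=Z^1(\W_{\QQ_p}/P,\widehat\HH)_L$ be the
scheme of parameters trivial on $P$. The spectral action gives an $L$-linear
functor $\mathscr V\mapsto\mathscr V*A$ from $\widehat\HH$-equivariant vector
bundles on $Z$ to $D(L)$. It takes the bundle attached to $V^\vee$, with its
tautological $\W_F$-action, to $T_{V^\vee}A$ with its $\W_F$-action. It takes
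multiplication by an invariant function $f$ on this bundle to
$T_{V^\vee}(z_f)$, where $z_f\in\End(A)$ is the excursion operator attached to
$f$ (\cite{FS} IX.5 and Corollary X.1.3).
\item[(c)] On representations of $H$, the operator $z_f$ is the element of the
Bernstein centre acting on each irreducible $\tau$ by $f(\varphi_\tau^\FS)$.
\item[(d)] The scheme $Z$ is of finite type and reduced (\cite{DHKM1}
Theorem 4.1).
\end{itemize}

\subsection{}

Here is the main result of this section.

\begin{prop}\label{bound}
Let $\tau$ and $\delta$ be as in \eqref{restr}, let $K_p$ be an open pro-$p$
subgroup of $H$ with $\tau^{K_p}\neq0$, and let $m$ be an integer such that
\[
h\big(\mathrm{sp}(\lambda^\FS(\delta)(\Phi))\big)<m .
\]
There are $\gamma\in I_F$ with $\theta(\gamma)\neq0$, and
$z\in\Oo[K_p\backslash H/K_p]$ acting on $\tau^{K_p}$ by a non-zero scalar, such
that $z(\gamma-1)^m$ annihilates $\mathrm H^j(i^*T_V\Ff)^{K_p}$ for all
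$j\in\ZZ$, $s\geqslant1$ and $\Ff\in D(\Oo/\ell^s)$.
\end{prop}

\begin{proof}
Let $B\in D(\Oo)$ be the image by $i_!$ of the compact induction to $H$ of the
trivial $\Oo$-character of $K_p$. It is compact, and $\End(B)$ is the Hecke
$\Oo$-algebra of $K_p$. Let $P$ and $Z$ be as in (b) for $A=B[1/\ell]$.

We first choose $\gamma$. Take $\gamma_0\in I_F$ with $\theta(\gamma_0)\neq0$.
Replacing it by a power, we may assume that it centralizes the finite group
$P_F/P$. We have $\Phi\gamma_0\Phi^{-1}\in\gamma_0^QP_F$. Raising $\gamma_0$ to
the order of $P_F/P$, we may thus assume that
$\Phi\gamma_0\Phi^{-1}\in\gamma_0^QP$. For any $\varphi\in Z(\qlb)$, the $2^n$
eigenvalues of $\spin(\varphi_F(\gamma_0))$ are then permuted by
$y\mapsto y^Q$, so they are roots of unity of order dividing
$\nu=Q^{(2^n)!}-1$. Put $\gamma=\gamma_0^\nu$. For every $\varphi\in Z(\qlb)$,
the element $\varphi_F(\gamma)$ is unipotent, and its logarithm $e_\varphi$
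satisfies
\begin{equation}\label{ad}
\mathrm{Ad}(\varphi_F(\Phi))e_\varphi=Qe_\varphi .
\end{equation}

We now choose a function $f$. Consider the affine space of monic polynomials of
degree $N$. For a partition $\mathbf b$ of $N$, the polynomials
\[
\prod_i\prod_{a=0}^{b_i-1}(T-y_iQ^a),\qquad y_i\in\qlb,
\]
form a closed subset defined over $\QQ$. Indeed, it is the image of a linear
subspace under the finite morphism taking $N$ roots to their polynomial. Let
$C$ be the union of these subsets over all $\mathbf b$ with
$h(\mathbf b)\geqslant m$. By assumption, the characteristic polynomial of
$\lambda^\FS(\delta)(\Phi)$ is not in $C$. Choose a polynomial function over
$\QQ$ vanishing on $C$ but not at this point, and let $f(\varphi)$ be its value
at the characteristic polynomial of $\Std(\varphi_F(\Phi))$. Then $f$ is an
invariant function on parameters, and $f(\varphi_\tau^\FS)\neq0$ by
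\eqref{restr}.

Let $\varphi\in Z(\qlb)$ be such that $f(\varphi)\neq0$. Then
$h(\mathrm{sp}(\Std(\varphi_F(\Phi))))<m$. By \eqref{ad} and Lemma \ref{sl2}, we
get $\spin(e_\varphi)^m=0$. It follows that the endomorphism
$f\cdot(\gamma^{-1}-1)^m$ of the bundle attached to $V^\vee$ vanishes at every
closed point of $Z$. By (d), it is zero. By (b), we deduce that
\begin{equation}\label{identity}
T_{V^\vee}(z_f)\circ(\gamma^{-1}-1)^m=0
\end{equation}
in $\End(T_{V^\vee}B[1/\ell])$. As $B$ and $T_{V^\vee}B$ are compact, forming
their endomorphism rings commutes with inverting $\ell$. Multiplying $f$ by a
power of $\ell$, we may therefore assume that $z=z_f$ lies in $\End(B)$ and
that \eqref{identity} holds in $\End(T_{V^\vee}B)$. By (c), $z$ acts on
$\tau^{K_p}$ by a non-zero scalar. Finally, (a) gives
\[
\mathrm H^j(i^*T_V\Ff)^{K_p}=\Hom(B,T_V\Ff[j])=\Hom(T_{V^\vee}B,\Ff[j]),
\]
and the action of $z(\gamma-1)^m$ on the left becomes composition with
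\eqref{identity} on the right.
\end{proof}

\section{Monodromy and Shimura varieties}\label{shimura}

In this section, we compare the bound of Section \ref{hecke} with the monodromy
of global Galois representations.

\subsection{}

A \emph{discrete parameter} of $\Sp_{2n}(F)$ is an $N$-dimensional
representation
\begin{equation}\label{discrete}
\phi=\bigoplus_i\sigma_i\boxtimes S_{a_i}
\end{equation}
of $\W_F\times\SL_2$ with trivial determinant, whose summands are irreducible,
orthogonal and pairwise non-isomorphic. Its packet $\Pi_\phi$ consists of
discrete series representations, and every discrete series representation lies
in such a packet. Let $\mathbf a(\phi)$ be the partition of $N$ formed by the
$a_i$, each repeated $\dim\sigma_i$ times. This is the Jordan type of the
monodromy operator of $\phi$.

\begin{theo}[\cite{Hansen} Theorem 1.1, Corollary 1.2]\label{constant}
The map $\lambda^\FS$ is constant on $\Pi_\phi$.
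\end{theo}

Indeed, Hansen proves that excursion operators take stable virtual characters
to stable virtual characters. The sum of the members of $\Pi_\phi$ is, up to a
scalar, the only stable linear combination of them (\cite{Arthur} Theorem
2.2.1, \cite{Moeglin}). So each excursion operator has the same eigenvalue on
all of them.

We write $\lambda^\FS(\phi)$ and $\lambda(\phi)$ for the values of
$\lambda^\FS$ and $\lambda$ on $\Pi_\phi$. The rest of the section is devoted
to the following inequality.

\begin{theo}\label{INEQ}
For any $n\geqslant2$ and any discrete parameter $\phi$ of $\Sp_{2n}(F)$, one
has
\[
h\big(\mathrm{sp}(\lambda^\FS(\phi)(\Phi))\big)\geqslant h(\mathbf a(\phi)).
\]
\end{theo}

\subsection{}

We choose new global data. Let $k$ be a totally real field of odd degree at
least $3$, with a place $w$ such that $k_w=F$. To obtain it, take by weak
approximation a rational polynomial of large odd degree which has only real
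roots, is Eisenstein at an auxiliary prime, and is $p$-adically close to a
polynomial defining $F\times\QQ_p\times\dots\times\QQ_p$, and apply Krasner's
lemma. Fix a real place $v_0$, and a finite place $u$ not dividing $p\ell$.

\begin{lemm}\label{globalize}
There are cuspidal automorphic representations $\Pi^\flat$ of $\Sp_{2n}(\AA)$
and $\Pi$ of $\GSp_{2n}(\AA)$ such that
\begin{enumerate}
\item $\Pi^\flat$ occurs in the restriction of $\Pi$, and
$\Pi^\flat_w\in\Pi_\phi$,
\item $\Pi_u$ is an unramified twist of the Steinberg representation,
\item $\Pi_\infty$ is cohomological for the trivial coefficient system.
\end{enumerate}
\end{lemm}

\begin{proof}
By the theorem on limit multiplicities of \cite{Clozel}, discrete series at
finitely many places of a semi-simple group can be prescribed. So there is a
cuspidal $\Pi^\flat$ which lies in $\Pi_\phi$ at $w$, is Steinberg at $u$, and is
at each real place a discrete series with the infinitesimal character of the
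trivial representation. Its central character $\omega^\flat$ is a character of
$\mu_2(\AA)$, trivial on $\mu_2(k)$, on $\mu_2(\AA_\infty)$ and on
$\mu_2(\AA_f)\cap U$ for some compact open subgroup $U$ of $\AA_f^\times$.

By \cite{Chevalley}, there is an open subgroup $U'\subseteq U$ such that every
element of $k^\times\cap U'$ is the square of an element of $k^\times\cap U$.
Suppose that $\zeta=yy'\in\mu_2(\AA_f)$ with $y\in k^\times$ and $y'\in U'$. Then
$y^2\in U'$, so one of $\pm y$ is in $U$, so one of $\pm\zeta$ is in $U$, and
$\omega^\flat(\zeta)=1$. Hence $\omega^\flat$ extends to a character $\omega$ of
the finite group $\AA^\times/k^\times\AA_\infty^\times U'$.

There is a cuspidal representation $\Pi$ with central character $\omega$ whose
restriction contains $\Pi^\flat$ (\cite{LS}, \cite{Xu2} Section 5). At a real
place, it is a discrete series with the central and infinitesimal characters of
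the trivial representation, whence (3). At $u$, it is a twist of the Steinberg
representation. Twisting $\Pi$ by a finite order Hecke character trivial at
infinity, we get (2).
\end{proof}

Because of the Steinberg component, the Arthur parameter of $\Pi^\flat$ is a
self-dual, regular algebraic, cuspidal representation $\widetilde\Pi$ of
$\GL_N(\AA)$ (\cite{KS} Section 2). Let $\Sigma$ be its Galois representation.
By \cite{BLGGT} Theorem 2.1.1, the component $\widetilde\Pi_w$ is tempered, hence
has parameter $\phi$, and
\begin{equation}\label{jordan}
\text{the monodromy operator of $\Sigma$ at $w$ has Jordan type
$\mathbf a(\phi)$.}
\end{equation}

\subsection{}

Since $[k:\QQ]$ is odd, $\GSp_{2n}$ has an inner form $\GG$ over $k$ which is
split at $v_0$ and at all finite places, and compact modulo its centre at the
other real places. The group $\Res_{k/\QQ}\GG$ carries a Shimura datum of
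abelian type, with reflex field $k$ embedded by $v_0$ (\cite{KS} Section 7). As
$k\neq\QQ$, the varieties $\Sh_K$ are projective. Their dimension is
$d=n(n+1)/2$. Matsushima's formula gives a decomposition
\begin{equation}\label{matsushima}
\mathrm H^j(\Sh_{K,\overline\QQ},\qlb)=
\bigoplus_{\tau_f}\tau_f^K\otimes R^j(\tau_f),
\end{equation}
where $\tau_f$ runs over the finite parts of the cohomological automorphic
representations of $\GG(\AA)$, and $R^j(\tau_f)$ is a finite-dimensional
representation of $\Gal(\overline\QQ/k)$.

\begin{theo}[\cite{KS} Theorem A, Proposition 8.2]\label{kretshin}
Let $\Pi$ be as in Lemma \ref{globalize}. There is a continuous homomorphism
$\rho:\Gal(\overline\QQ/k)\to\GSpin_N(\qlb)$, whose image has reductive Zariski
closure, such that $\Std\circ\rho\simeq\Sigma$. Moreover, there is a finite set
of representations $\tau_f$, each isomorphic to $\Pi$ at almost all places, such
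that the virtual representation $\sum_{\tau_f}\sum_j(-1)^jR^j(\tau_f)$ is a
non-zero multiple of a character twist of $\spin\circ\rho$ or of its dual.
\end{theo}

The group $\HH=(\Res_{k/\QQ}\GG)_{\QQ_p}$ is of the form considered in Paragraph
\ref{FSfacts}, its first factor being the one at $w$. At the place $w$ of the
reflex field, the local reflex field is $F$, and the representation of
$\widehat\HH\rtimes\W_F$ defined by the Hodge cocharacter is $V$. (Whether it is
$\spin\circ\mathrm{pr}$ or its dual is a matter of convention, and we have
allowed both.)

\begin{theo}[\cite{DHKZ2}]\label{igusa}
Let $K^p$ be a sufficiently small level away from $p$, and let $s\geqslant1$.
There are an object $\Ff\in D(\Oo/\ell^s)$ and $H\times I_F$-equivariant
isomorphisms
\[
\varinjlim_{K_p}\mathrm H^j(\Sh_{K_pK^p,\overline\QQ_p},\Oo/\ell^s)\simeq
\mathrm H^{j-d}(i^*T_V\Ff),\qquad j\in\ZZ.
\]
\end{theo}

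Here $\Ff$ is the direct image of the constant sheaf on the Igusa stack, and the
formula comes by base change from the Cartesian square which presents the
Shimura variety as a fibre product over $\mathrm{Bun}_\HH$. See \cite{DHKZ2} 1.2
and 1.4, and \cite{DHKZ1} Theorem IV for the case of Hodge type. We have left
out a Tate twist, which is invisible to $I_F$.

\subsection{}

We now prove Theorem \ref{INEQ}. Put $m=h(\mathbf a(\phi))$. Let $e$ be the
monodromy operator of $\rho$ at $w$, that is, the nilpotent element such that
$\rho(\gamma)=\exp(\theta(\gamma)e)$ on an open subgroup of $I_F$. By
\eqref{jordan} and Lemma \ref{sl2}, $m$ is an integer and
\begin{equation}\label{nonzero}
\spin(e)^m\neq0 .
\end{equation}
Assume, for a contradiction, that $h(\mathrm{sp}(\lambda^\FS(\phi)(\Phi)))<m$.

Let $\tau$ be a cohomological automorphic representation of $\GG(\AA)$ whose
finite part is one of those of Theorem \ref{kretshin}. Restricting automorphic
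forms to the derived group $\GG'$, we find an automorphic representation
$\tau^\flat$ of $\GG'(\AA)$ occurring in the restriction of $\tau$. It has the
infinitesimal character of the trivial representation, and the same Satake
parameters as $\Pi^\flat$ at almost all places. The group $\GG'$ is an inner
form of $\Sp_{2n}$, split at all finite places, with discrete series at all real
places. So \cite{Taibi} Theorem 4.0.1 applies. By strong multiplicity one, the
Arthur parameter of $\tau^\flat$ is $\widetilde\Pi$, hence
$\tau_w^\flat\in\Pi_\phi$.

Choose a small level $K=K_pK^p$ such that $K_p$ is pro-$p$ and
$\tau_f^K\neq0$. Proposition \ref{bound} applies to the component of $\tau$
above $p$, with $\delta=\tau^\flat_w$, and gives elements $z$ and $\gamma$. Take
$K_p$-invariants in Theorem \ref{igusa}. Since $K_p$ is pro-$p$, we find that
$z(\gamma-1)^m$ annihilates the cohomology of $\Sh_K$ with coefficients in
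$\Oo/\ell^s$. As $z$ and $\gamma$ do not depend on $s$, it annihilates
\eqref{matsushima} as well. But $z$ acts on $\tau_f^K$ by a non-zero scalar, so
$(\gamma-1)^m$ is zero on $R^j(\tau_f)$ for all $j$. The same then holds with
$\gamma$ replaced by any of its powers. As $\theta(\gamma)\neq0$, the $m$-th
power of the monodromy operator of $R^j(\tau_f)$ at $w$ is zero.

The vanishing of the $m$-th power of the monodromy at $w$ is preserved by
subquotients, direct sums, duals and character twists. The representation
$\spin\circ\rho$ of $\Gal(\overline\QQ/k)$ is semi-simple. By Theorem
\ref{kretshin}, each of its irreducible summands is, up to a twist and possibly
a dual, a subquotient of one of the $R^j(\tau_f)$. Thus $\spin(e)^m=0$, which
contradicts \eqref{nonzero}. \qed

\section{Fargues--Scholze parameters of symplectic groups}\label{symplectic}

In this section, we deduce Theorem \ref{SP} from Theorem \ref{INEQ}.

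\subsection{}

Let $\phi$ be a discrete parameter as in \eqref{discrete}. For $t\geqslant1$,
put
\[
\phi_t=\bigoplus_i\sigma_i\boxtimes S_{a_i+2t},\qquad
\mu_t=\bigoplus_i\bigoplus_{j=1}^t
\left(\sigma_i|\cdot|^{(a_i-1)/2+j}\oplus\sigma_i|\cdot|^{-(a_i-1)/2-j}\right).
\]
The summands of $\phi_t$ are orthogonal and distinct, and its determinant is
trivial since each $\sigma_i$ is self-dual. It is thus a discrete parameter of
a symplectic group of rank $n+rt$, where $r=\sum_i\dim\sigma_i$.

\begin{lemm}\label{stretch}
One has $\lambda^\FS(\phi_t)\simeq\lambda^\FS(\phi)\oplus\mu_t$.
\end{lemm}

\begin{proof}
We use the following result of M{\oe}glin on Jacquet modules (\cite{Moeglin};
see \cite{Xu1} Lemma 7.3 and Proposition 8.1). Suppose that a discrete
parameter $\phi'$ contains $\sigma\boxtimes S_a$ with $a\geqslant3$, but not
$\sigma\boxtimes S_{a-2}$. Let $\phi''$ be obtained by replacing the former by
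the latter, and let $\kappa$ be the cuspidal representation with parameter
$\sigma$. Then each member of $\Pi_{\phi'}$ embeds in
$\kappa|\det|^{(a-1)/2}\rtimes\delta$ for some $\delta\in\Pi_{\phi''}$. By
Paragraph \ref{FSfacts}, it follows that
\[
\lambda^\FS(\phi')\simeq\lambda^\FS(\phi'')\oplus\sigma|\cdot|^{(a-1)/2}
\oplus\sigma|\cdot|^{-(a-1)/2}.
\]
Number the summands of $\phi$ so that $a_1\leqslant a_2\leqslant\cdots$.
Starting from $\phi_t$, lower the first block from $a_1+2t$ to $a_1$ by steps of
$2$, then the second one, and so on. While the $i$-th block is being lowered,
any other block with the same $\sigma_i$ has size less than $a_i$ or greater
than $a_i+2t$. The result above therefore applies at each step, and we end at
$\phi$.
\end{proof}

\subsection{}

The next lemma says that one missing eigenvalue costs a term of order $t^2$.

\begin{lemm}\label{segments}
Let $X$ be a multiset of cardinality $N$, written as a sum of $r$ segments. Let
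$M_t$ be the multiset of the $2rt$ elements which are added when each of these
segments is lengthened by $t$ at both ends. Let $Y\neq X$ be a multiset of $N$
elements of $\qlb^\times$. Then
\[
8h(Y+M_t)\leqslant(4r-2)t^2+O(t)\qquad\text{as }t\to\infty .
\]
\end{lemm}

\begin{proof}
Choose $y$ whose multiplicity in $Y$ is smaller than in $X$. Call \emph{line} a
coset of $Q^\ZZ$ in $\qlb^\times$. Let $\mathscr L$ be the line of $y$, and let
$s\geqslant1$ be the number of the given segments of $X$ lying in $\mathscr L$.
The multiplicity of $y$ in $X+M_t$ is at most $s$. So its multiplicity in
$Y+M_t$ is at most $s-1$.

Choose a base point on each line meeting $X+Y$, taking $y$ on $\mathscr L$. Let
$c\geqslant0$ be such that every element of $X+Y$ is a base point times $Q^j$
with $|j|\leqslant c$. For the elements of $Y+M_t$, we then have
$|j|\leqslant t+c$.

Now write $Y+M_t$ as a sum of segments, of lengths $b_i$. All of them have
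length at most $b=2t+2c+1$. Call \emph{short} those which lie in $\mathscr L$
and do not contain $y$. Their length is at most $t+c\leqslant b-t$. The
multiset $Y+M_t$ has at least $2st$ elements on $\mathscr L$, and at most $s-1$
segments contain $y$. So the short segments have total length at least
\[
2st-(s-1)b\geqslant2t-r(2c+1).
\]
Since $\sum_ib_i=N+2rt$, we obtain
\[
8h(\mathbf b)\leqslant\sum_ib_i^2\leqslant b(N+2rt)-t\big(2t-r(2c+1)\big).
\]
The right hand side is $(4r-2)t^2+O(t)$, and does not depend on the
decomposition.
\end{proof}

\subsection{}

We now prove Theorem \ref{SP}. Both $\lambda$ and $\lambda^\FS$ satisfy
\eqref{eqind}, and they agree for general linear groups and for the trivial
group $\Sp_0$. We may thus assume that $\pi$ is cuspidal. It then belongs to
$\Pi_\phi$ for some discrete parameter $\phi$. Put
\[
X=\mathrm{sp}(\lambda(\phi)(\Phi)),\qquad
Y=\mathrm{sp}(\lambda^\FS(\phi)(\Phi)).
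\]
The multiset $X$ is a sum of $r$ segments: each eigenvalue $\alpha$ of
$\sigma_i(\Phi)$ gives the segment from $\alpha Q^{-(a_i-1)/2}$ to
$\alpha Q^{(a_i-1)/2}$. The corresponding multiset $M_t$ is
$\mathrm{sp}(\mu_t(\Phi))$. Apply Theorem \ref{INEQ} to $\phi_t$, which is
possible since $n+rt\geqslant2$. Together with Lemma \ref{stretch}, it gives
\[
8h(Y+M_t)\geqslant8h(\mathbf a(\phi_t))\geqslant
\sum_i\dim\sigma_i\cdot\big((a_i+2t)^2-1\big)\geqslant4rt^2
\]
for all $t\geqslant1$. By Lemma \ref{segments}, this forces $Y=X$.

The element $\Phi$ was only required to satisfy $|\Phi|>1$. Hence
$\lambda(\pi)$ and $\lambda^\FS(\pi)$ have the same trace at all such elements.
Given any $x\in\W_F$, the difference of their traces at $x\Phi^j$ vanishes for
large $j$. By the Cayley--Hamilton theorem, it satisfies a linear recurrence in
$j$ with non-zero constant coefficient, so it vanishes for $j=0$ too. The two
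representations, being semi-simple, are isomorphic.

Finally, two semi-simple homomorphisms to $\SO_N$ which are conjugate in $\GL_N$
are conjugate in $\mathrm O_N=\SO_N\times\{\pm1\}$, hence in $\SO_N$. \qed

\section{Proof of the main theorem}\label{final}

We return to an arbitrary quasi-split classical group $G$.

\subsection{}\label{reduction}

Let $\pi$ be an integral irreducible $\qlb$-representation of $G$, with stable
lattice $L$, and let $\overline\pi$ be a component of $\rl(\pi)$. Fix an open
pro-$p$ subgroup $U$ such that $\overline\pi^U\neq0$.

By Theorem \ref{CENTRE}, $z_{x,j}$ preserves the $\zlb$-valued functions in the
compact induction of the trivial character of $U$. By Frobenius reciprocity, it
thus acts on the $U$-fixed vectors of any smooth $\qlb$-representation through
a fixed element $T_{x,j}$ of $\zlb[U\backslash G/U]$. As taking $U$-invariants
is exact, $\overline\pi^U$ is a subquotient of $L^U\otimes\flb$. In particular
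$L^U$ is a non-zero lattice in $\pi^U$, on which $T_{x,j}$ acts by
$c_j(\lambda(\pi)(x))$. We conclude that
\begin{itemize}
\item[$(*)$] the scalar $c_j(\lambda(\pi)(x))$ is in $\zlb$, and $T_{x,j}$ acts
on $\overline\pi^U$ by its image in $\flb$.
\end{itemize}
This image therefore depends only on $\overline\pi$.

\subsection{}

We prove Theorem \ref{MAIN}. Apply $(*)$ to $\pi_1$, $\pi_2$ and a common
component $\overline\pi$. For every $x\in\W_E$, the characteristic polynomials
of $\lambda(\pi_1)(x)$ and $\lambda(\pi_2)(x)$ have coefficients in $\zlb$ and
are congruent. As inertia acts through a finite quotient, $\lambda(\pi_1)$ and
$\lambda(\pi_2)$ are integral. By the Brauer--Nesbitt theorem, they have the
same reduction mod $\ell$.

By \cite{Vigl} 1.3, 1.4 and Theorem 1.6, an irreducible representation $\tau$ of
$\GL_N(E)$ is integral if and only if $\lambda(\tau)$ is. In that case, all
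components of $\rl(\tau)$ have the same supercuspidal support, namely the one
corresponding to the reduction of $\lambda(\tau)$. This gives (1) and (2).

The functor of Whittaker coinvariants is exact and commutes with reduction of
lattices. So $\rl(\tau)$ has no generic component if $\tau$ is not generic. If
$\tau$ is generic, it has exactly one (\cite{Vigb} III.1). Moreover, a generic
irreducible $\flb$-representation is determined by its supercuspidal support
(\cite{Vigb} III.5.10). With (2), this proves the equivalence and the uniqueness
in (3). Finally, the transfer of a tempered representation is tempered, hence
generic. Unless $G$ is the split $\SO_2(F)$, its centre is compact and its
cuspidal representations are tempered. \qed

\subsection{}

We prove Corollary \ref{MODL}. The equality \eqref{comp} holds by Theorem
\ref{SP} if $G$ is symplectic, and by \cite{DHKZ2} 1.3 otherwise. Therefore
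$z_{x,j}$ is the excursion operator attached to the function
$\varphi\mapsto c_j(\Std(\varphi(x)))$. This function is defined over $\ZZ$. So
the operator is defined over $\zlb$, and its reduction is the excursion
operator over $\flb$ attached to the same function (\cite{FS} VIII.4, IX.4). The
latter acts on $\overline\pi$ by $c_j(\lambda^\FS(\overline\pi)(x))$. Comparing
with $(*)$ and using the Brauer--Nesbitt theorem, we find that the reduction of
$\lambda(\pi)$ is $\lambda^\FS(\overline\pi)$. The corollary now follows from
\cite{Vigl} Theorem 1.6. \qed

\end{document}
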